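# Amenability of Fourier-type algebras: every exponent, the cb-multiplier norm, and the exact constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forrest and Runde proved that the Fourier algebra $A(G)$ of a locally compact group is amenable if and only if $G$ is virtually abelian. We prove the same characterization for every Figà-Talamanca–Herz algebra $A_p(G)$, $1<p<\infty$. We also prove it for the closure of $A(G)$ in the cb-multiplier norm, as conjectured by Forrest and Runde. Finally, we compute the amenability constant of $A(G)$ for every locally compact group, which proves a conjecture of Choi and Ghandehari.

## 1. Introduction

Throughout, $G$ is a locally compact group and $\Gamma$ is the same group with the discrete topology. A group is *virtually abelian* if it has an abelian subgroup of finite index.

An *approximate diagonal* for a Banach algebra $\mathcal A$ is a bounded net $(w_\alpha)$ in the Banach space projective tensor product $\mathcal A\hat\otimes\mathcal A$ such that
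$$a\cdot w_\alpha-w_\alpha\cdot a\to0,\qquad a\,\Delta(w_\alpha)\to a\qquad(a\in\mathcal A),$$
where $\Delta$ is the multiplication map. The algebra is *amenable* if such a net exists. Its *amenability constant* $\mathrm{AM}(\mathcal A)$ is the infimum of the bounds of such nets, and is $\infty$ if there are none.

Let $1<p<\infty$, with conjugate exponent $p'$. For $\xi\in L^p(G)$ and $\eta\in L^{p'}(G)$ put
$$[\xi,\eta](x)=\int_G\xi(x^{-1}t)\eta(t)\,dt .$$
The Figà-Talamanca–Herz algebra $A_p(G)$ consists of the sums $\sum_n[\xi_n,\eta_n]$ with $\sum_n\|\xi_n\|_p\|\eta_n\|_{p'}<\infty$. The norm is the infimum of the latter sums. Thus $A_2(G)=A(G)$.

Let $A_{cb}(G)$ be the closure of $A(G)$ in the algebra $M_{cb}A(G)$ of completely bounded multipliers. Finally, put
$$\nabla=\{(x,x^{-1}):x\in G\},\qquad \mathrm{AD}(G)=\|1_\nabla\|_{B(\Gamma\times\Gamma)}\in[1,\infty].$$

### Previous results

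Forrest and Runde [FR1] proved that $A(G)$ is amenable if and only if $G$ is virtually abelian. The "if" part is in [LLW]. To my knowledge, the best later results are as follows.

* **Other exponents.** Runde [R2] proved that $\mathrm{AM}(A_p(G))=1$ if and only if $G$ is abelian. Amenability of $A_p(G)$ for virtually abelian $G$ follows from the case $p=2$. I know of no earlier proof of the converse for any $p\ne2$.

* **The cb-multiplier norm.** Forrest and Runde [FR2] proved that $\mathrm{AM}(A_{cb}(G))<2/\sqrt3$ forces $G$ to be abelian. They conjectured that $A_{cb}(G)$ is amenable only for virtually abelian $G$. The main theorem of Runde's preprint [R3] says that amenability of $A_{cb}(G)$ makes the almost periodic compactification of $\Gamma$ virtually abelian. That paper leaves the conjecture open for non-amenable groups with no closed free subgroup of rank two. We do not use it.

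* **The constant.** For finite $G$, Johnson [Jo] proved that $\mathrm{AM}(A(G))=|G|^{-1}\sum_{\pi\in\hat G}d_\pi^3$, where $d_\pi$ is the degree of $\pi$. Runde [R1] proved that $\mathrm{AD}(G)\le \mathrm{AM}(A(G))\le\sup_\pi d_\pi$ in general. Choi [Ch] expressed $\mathrm{AD}(G)$ through the Plancherel measure for countable virtually abelian groups. Choi and Ghandehari [CG] improved the upper bound for discrete groups and conjectured that always $\mathrm{AM}(A(G))=\mathrm{AD}(G)$. They verified this in special cases, including countable groups with just two degrees of irreducible representations.

### New results

**Theorem A.** *For a locally compact group $G$ the following are equivalent.*

1. *$G$ is virtually abelian.*
2. *$A_p(G)$ is amenable for every $p\in(1,\infty)$.*
3. *$A_p(G)$ is amenable for some $p\in(1,\infty)$.*
4. *$A_{cb}(G)$ is amenable.*
5. *$1_\nabla\in M_{cb}A(\Gamma\times\Gamma)$.*

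Let $H$ be the *FC-centre* of $G$, that is, the normal subgroup of elements with finitely many conjugates. Suppose that $G$ is virtually abelian. Then the index $k=[G:H]$ and the commutator subgroup $F=[H,H]$ are finite. For $\rho\in\hat F$, all irreducible unitary representations of the abstract group $H$ whose restriction to $F$ contains $\rho$ have the same degree $j_\rho$. These facts are proved in Lemma 6. Define
$$J_s(G)=\frac1{|F|}\sum_{\rho\in\hat F}d_\rho^{\,2}\,(k\,j_\rho)^s\qquad(s>0).$$
If $G$ is not virtually abelian, put $J_s(G)=\infty$.

A representation is *monomial* if it is induced from a one-dimensional representation of a subgroup.

**Theorem B.** *For every locally compact group $G$,*
$$\mathrm{AM}(A(G))=\mathrm{AM}(A_{cb}(G))=\mathrm{AD}(G)=J_1(G).$$
*For $1<p<\infty$ and $\theta=2/\max(p,p')$,*
$$J_\theta(G)\le \mathrm{AM}(A_p(G))\le J_1(G).$$
*The first inequality is an equality if every irreducible representation of $H$ is monomial.*

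For finite $G$, the number $J_1(G)$ is Johnson's expression. The monomial condition holds when $G$ is virtually abelian and $H$ is nilpotent. For example, if $P\le GL_n(\mathbb Z)$ is finite, then
$$\mathrm{AM}\big(A_p(\mathbb Z^n\rtimes P)\big)=\mathrm{AM}\big(A_p(\mathbb T^n\rtimes P)\big)=|P|^{2/\max(p,p')}.$$

**Sources of ideas.** The use of the anti-diagonal, and of matrix subalgebras of the group von Neumann algebra, comes from [FR1]. Averaging along the diagonal was used for compact groups in [Jo] and [FSS]. The analytic families in Section 3 are those of the Riesz–Thorin theorem, and the invariant $L_1$ defined there is suggested by Choi's Plancherel formula. The matrix in Section 4 is a variant of the adjacency matrix of the hypercube, a well-known example of a $0$–$1$ matrix with large Schur multiplier norm.

## 2. Standard facts

We write $\lambda$ for the left regular representation and $\tau$ for the canonical trace on $VN(\Gamma)$. We use the following results.

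**(F1)** [Ey] For a discrete group $\Lambda$ we have $B(\Lambda)=C^*(\Lambda)^*$. Each $u\in B(\Lambda)$ is a coefficient $\langle\pi(\cdot)\xi,\eta\rangle$ of a unitary representation, with $\|\xi\|\|\eta\|=\|u\|$. Closed balls of $B(\Lambda)$ are closed under pointwise limits. Translations and the map $u\mapsto\check u$, where $\check u(x)=u(x^{-1})$, are isometries. The inclusion $A(G)\subset B(\Gamma)$ is isometric.

**(F2)** (Leptin, Herz; see [H1, H2].) The Banach algebra $A_p(G)$ has a bounded approximate identity if and only if $G$ is amenable. In that case $A(G)$ has an approximate identity bounded by $1$, and $A(G)\subset A_p(G)$ contractively with dense range.

**(F3)** [dCH, Jol] A continuous function $u$ lies in $M_{cb}A(G)$ with norm at most $C$ if and only if $u(st^{-1})=\langle\xi(s),\eta(t)\rangle$ for some Hilbert space valued maps with $\sup\|\xi\|\cdot\sup\|\eta\|\le C$. For discrete groups, closed balls of $M_{cb}A$ are closed under pointwise limits. For amenable $G$ we have $M_{cb}A(G)=B(G)$ isometrically.

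**(F4)** [Ka, Sm] If a discrete group is not virtually abelian, then its von Neumann algebra is not of type I. It therefore has a nonzero summand of type $\mathrm{II}_1$.

**(F5)** [Ne] No group is a finite union of cosets of subgroups of infinite index.

**(F6)** [Ru, Theorem 7.5.2] A closed subgroup $D$ of a locally compact abelian group $X$ is a set of synthesis. That is, every $u\in A(X)$ vanishing on $D$ is a norm limit of elements whose supports are compact and disjoint from $D$.

The map $u\mapsto\check u$ is an isometric algebra isomorphism from $A_p(G)$ onto $A_{p'}(G)$. **We therefore assume from now on that $p\ge2$, so that $\theta=2/p\in(0,1]$.**

**Lemma 1.** *Let $\mathcal A$ be $A_p(G)$, $A_{cb}(G)$ or $M_{cb}A(G)$. Let $(w_\alpha)$ be an approximate diagonal for $\mathcal A$, and evaluate its terms as functions on $G\times G$. For each $g\in G$,*
$$w_\alpha(gx,x)\to\delta_e(g)$$
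*uniformly for $x$ in compact sets.*

*Proof.* The norm of $\mathcal A$ dominates the supremum norm. Hence, for $a\in\mathcal A$, both $(a(x)-a(y))w_\alpha(x,y)$ and $a(x)(w_\alpha(x,x)-1)$ tend to $0$ uniformly.

Fix $x_0\in G$. If $g\ne e$, choose $a$ with $a(gx_0)\ne a(x_0)$. If $g=e$, choose $a$ with $a(x_0)\neq0$. Since $a$ is continuous, we get the stated convergence uniformly near $x_0$. ∎

In particular $w_\alpha(x,y^{-1})\to1_\nabla(x,y)$ pointwise. For both the $B$-norm and the cb-multiplier norm, the function $u(x)v(y^{-1})$ on $\Gamma\times\Gamma$ has norm at most $\|u\|\|v\|$. So (F1) and (F3) give the following observations, essentially those of [R1] and [FR2]:
$$\mathrm{AD}(G)\le\mathrm{AM}(A(G)),\tag{1}$$
$$A_{cb}(G)\text{ or }M_{cb}A(G)\text{ amenable}\ \Longrightarrow\ 1_\nabla\in M_{cb}A(\Gamma\times\Gamma).\tag{2}$$

## 3. A lower bound for every exponent

A *matrix family* in a von Neumann algebra is a finite family $(q_r,d_r)$ with the following properties. The $q_r$ are pairwise orthogonal projections, and $q_r=\sum_a m^r_{aa}$ for some system of $d_r\times d_r$ matrix units $(m^r_{ab})$ in the algebra. For $s>0$ put
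$$L_s(\Gamma)=\sup\Big\{\sum_rd_r^{\,s}\,\tau(q_r):\ (q_r,d_r)\text{ is a matrix family in }VN(\Gamma)\Big\}.$$
A type $\mathrm{II}_1$ algebra contains a unital copy of every matrix algebra. Thus (F4) gives
$$L_s(\Gamma)=\infty\quad\text{if $G$ is not virtually abelian.}\tag{3}$$

Let $W=C^*(\Gamma)^{**}$, and regard elements of $B(\Gamma)$ as normal functionals on $W$. We identify $VN(\Gamma)$ with a central summand of $W$. On that summand the functional $\delta_e\in B(\Gamma)$ is $\tau$.

**Lemma 2.** *Let $\psi\in B(\Gamma)$, and suppose that $(g,h)\mapsto\psi(gh)$ has norm at most $C$ in $B(\Gamma\times\Gamma)$. Then every matrix family in $W$ satisfies*
$$\sum_rd_r|\psi(q_r)|\le C.$$

*Proof.* By (F1) there are commuting unitary representations $\pi_1,\pi_2$ of $\Gamma$ and vectors with $\|\xi\|\|\eta\|\le C$ such that $\psi(gh)=\langle\pi_1(g)\pi_2(h)\xi,\eta\rangle$. Extend $\pi_1$ and $\pi_2$ to normal representations of $W$. Their ranges still commute. By linearity and separate weak\* continuity,
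$$\psi(xy)=\langle\pi_1(x)\pi_2(y)\xi,\eta\rangle\qquad(x,y\in W).$$

Put $V_r=\sum_{a,b}\pi_1(m^r_{ab})\pi_2(m^r_{ba})$. Then
$$V_r^*=V_r,\qquad V_r^2=\pi_1(q_r)\pi_2(q_r),\qquad V_rV_{r'}=0\quad(r\neq r').$$
Hence $\|\sum_r\omega_rV_r\|\le1$ for all unimodular scalars $\omega_r$. Also
$$\langle V_r\xi,\eta\rangle=\psi\Big(\sum_{a,b}m^r_{ab}m^r_{ba}\Big)=d_r\psi(q_r).$$
Now choose $\omega_r$ so that $\omega_r\psi(q_r)=|\psi(q_r)|$. ∎

Since $\delta_e(gh)=1_\nabla(g,h)$, the case $\psi=\delta_e$ gives
$$L_1(\Gamma)\le\mathrm{AD}(G).\tag{4}$$

For $p\ne2$ we cannot apply Lemma 2 to $\delta_e$ directly. Instead we place $\delta_e$ in an analytic family to which the lemma applies along one vertical line.

**Proposition 3.** $L_\theta(\Gamma)\le\mathrm{AM}(A_p(G))$.

*Proof.* Suppose that $\mathrm{AM}(A_p(G))<C<\infty$. An amenable Banach algebra has a bounded approximate identity, so $G$ is amenable by (F2). By Reiter's condition there is a net of nonnegative functions $\zeta_\beta\in C_c(G)$ with
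$$\|\zeta_\beta\|_2=1,\qquad\|\lambda(g)\zeta_\beta-\zeta_\beta\|_2\to0\quad(g\in G).$$

*Step 1: deforming an approximate diagonal.* Call $u=[\xi,\eta]$ *elementary* if $\xi$ and $\eta$ are integrable simple functions with $\|\xi\|_p=\|\eta\|_{p'}=1$. The closed absolutely convex hull of the elementary functions is the unit ball of $A_p(G)$. So there is an approximate diagonal consisting of finite sums
$$w_\alpha=\sum_ic_{\alpha i}\,u_{\alpha i}\otimes v_{\alpha i},\qquad\sum_i|c_{\alpha i}|\le C,$$
in which all $u_{\alpha i}$ and $v_{\alpha i}$ are elementary. Fix a representation $[\xi,\eta]$ for each of them.

Let $\Omega=\{z\in\mathbb C:0<\operatorname{Re}z<2\}$. For elementary $u=[\xi,\eta]$ and $z\in\Omega$ put
$$u^z=\big[\operatorname{sgn}(\xi)\,|\xi|^{pz/2},\ \operatorname{sgn}(\eta)\,|\eta|^{p'(1-z/2)}\big].$$
Here $\operatorname{sgn}t=t/|t|$, and each entry is $0$ where the original function vanishes. The function $u^z$ is a finite linear combination of fixed continuous functions, with coefficients entire in $z$. For $q=2/\operatorname{Re}z$, its two entries are unit vectors of $L^q(G)$ and $L^{q'}(G)$. Therefore
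$$u^\theta=u,\qquad\|u^z\|_\infty\le1\ \ (z\in\Omega),\qquad\|u^z\|_{A(G)}\le1\ \ (\operatorname{Re}z=1).\tag{5}$$
Put $w^z_\alpha(x,y)=\sum_ic_{\alpha i}u^z_{\alpha i}(x)v^z_{\alpha i}(y)$. Then $|w_\alpha^z|\le C$.

*Step 2: averaging.* Define
$$\psi^z_{\alpha\beta}(g)=\int_Gw^z_\alpha(gx,x)\,\zeta_\beta(gx)\zeta_\beta(x)\,dx=\sum_ic_{\alpha i}\,\big[v^z_{\alpha i}\zeta_\beta,\ u^z_{\alpha i}\zeta_\beta\big](g).$$
By (5), the entries on the right have $L^2$-norm at most $1$. Hence $\|\psi^z_{\alpha\beta}\|_{B(\Gamma)}\le C$ for every $z\in\Omega$.

Fix ultrafilters refining the order filters of the two nets. Taking limits along them, set
$$\psi^z(g)=\lim_\beta\lim_\alpha\psi^z_{\alpha\beta}(g).$$
Then $\|\psi^z\|_{B(\Gamma)}\le C$ by (F1). By Montel's theorem, $z\mapsto\psi^z(g)$ is holomorphic for each $g$. The map $z\mapsto\psi^z\in B(\Gamma)$ is thus bounded, and holomorphic when tested against the norming subspace $\mathbb C\Gamma\subset C^*(\Gamma)$. By the Cauchy estimates it is holomorphic in norm.

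Since each $\zeta_\beta$ has compact support, Lemma 1 gives
$$\psi^\theta=\delta_e.\tag{6}$$

*Step 3: the line $\operatorname{Re}z=1$.* Fix $z$ on this line. By left invariance of Haar measure,
$$\psi^z_{\alpha\beta}(gh)=\int_Gw^z_\alpha(gx,h^{-1}x)\,\zeta_\beta(gx)\zeta_\beta(h^{-1}x)\,dx.$$
Compare this with
$$\Psi_{\alpha\beta}(g,h)=\int_Gw^z_\alpha(gx,h^{-1}x)\,\zeta_\beta(x)^2\,dx.$$
The difference is at most
$$C\big(\|\lambda(g^{-1})\zeta_\beta-\zeta_\beta\|_2+\|\lambda(h)\zeta_\beta-\zeta_\beta\|_2\big),$$
independently of $\alpha$. Hence $\psi^z(gh)=\lim_\beta\lim_\alpha\Psi_{\alpha\beta}(g,h)$.

For each fixed $x$, the function $(g,h)\mapsto w^z_\alpha(gx,h^{-1}x)$ has norm at most $C$ in $B(\Gamma\times\Gamma)$, by (5) and (F1). Pairing with finitely supported functions shows that the average $\Psi_{\alpha\beta}$ has the same bound. So does the pointwise limit $(g,h)\mapsto\psi^z(gh)$. Thus Lemma 2 applies to $\psi^z$.

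*Step 4: interpolation.* Let $(q_r,d_r)$ be a matrix family in $VN(\Gamma)\subset W$, and let $d=\max_rd_r$. The function
$$R(z)=\psi^z\Big(\sum_rd_r^{\,z}q_r\Big)$$
is holomorphic on $\Omega$ and satisfies $|R(z)|\le Cd^{\operatorname{Re}z}$. On the line $\operatorname{Re}z=1$, Lemma 2 gives $|R(z)|\le C$.

For $0<\varepsilon<\theta$, the three lines theorem on the strip $\varepsilon\le\operatorname{Re}z\le1$ gives $|R(\theta)|\le Cd^\varepsilon$. Letting $\varepsilon\to0$ and using (6), we obtain
$$\sum_rd_r^{\,\theta}\tau(q_r)=R(\theta)\le C.\qquad∎$$

## 4. The anti-diagonal as a cb-multiplier

We show that if the FC-centre has infinite index, then the kernel $1_\nabla(st^{-1})$ contains arbitrarily large hypercube matrices.

Given $g_1,\dots,g_n\in\Gamma$ and $\epsilon\in\{0,1\}^n$, write
$$a(\epsilon)=g_1^{\epsilon_1}\cdots g_n^{\epsilon_n},\qquad\bar\epsilon=(1-\epsilon_1,\dots,1-\epsilon_n).$$
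For $\epsilon,\delta\in\{0,1\}^n$ put
$$P(\epsilon,\delta)=a(\delta)^{-1}a(\epsilon),\qquad Q(\epsilon,\delta)=a(\bar\epsilon)^{-1}a(\bar\delta).$$
Identify $\{0,1\}^n$ with $(\mathbb Z/2)^n$. Let $S_n$ be the set of the $n+1$ words $0^r1^{n-r}$, $0\le r\le n$.

**Lemma 4.** *Suppose that the FC-centre $H$ has infinite index in $\Gamma$. For every $n$ there are $g_1,\dots,g_n\in\Gamma$ such that, for all $\epsilon,\delta\in\{0,1\}^n$:*

*(a) if $\epsilon\ne\delta$, then neither $P(\epsilon,\delta)$ nor $Q(\epsilon,\delta)$ lies in $H$;*

*(b) $P(\epsilon,\delta)=Q(\epsilon,\delta)$ if and only if $\epsilon+\delta\in S_n$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Suppose that $g_1,\dots,g_n$ have been chosen. We must choose $g=g_{n+1}$. Fix $\epsilon,\delta\in\{0,1\}^n$, with associated pair $(P,Q)$. Appending one bit to each word changes the pair as follows.

| appended bits $(\epsilon_{n+1},\delta_{n+1})$ | new pair |
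|---|---|
| $(1,0)$ | $(Pg,\ Qg)$ |
| $(0,1)$ | $(g^{-1}P,\ g^{-1}Q)$ |
| $(1,1)$ | $(g^{-1}Pg,\ Q)$ |
| $(0,0)$ | $(P,\ g^{-1}Qg)$ |

Let $t=\epsilon+\delta$. Note that $t1\in S_{n+1}$ if and only if $t\in S_n$, while $t0\in S_{n+1}$ if and only if $t=0$.

Consider the first two rows. The new entries are equal exactly when $P=Q$, so (b) holds for every $g$. Condition (a) holds provided $g$ avoids finitely many cosets of $H$.

Consider the last two rows. If $\epsilon=\delta$, then $P=Q=e$, and both conditions hold. If $\epsilon\ne\delta$, then $P,Q\notin H$, and (a) persists because $H$ is normal. Condition (b) now asks that $g^{-1}Pg\ne Q$ and $g^{-1}Qg\ne P$. The elements $g$ violating this lie in at most one coset of the centralizer of $P$ and at most one coset of the centralizer of $Q$. Both centralizers have infinite index, since $P,Q\notin H$.

Over all pairs $\epsilon,\delta$, we have excluded finitely many cosets of subgroups of infinite index. By (F5), a suitable $g$ exists. ∎

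**Proposition 5.** *If $1_\nabla\in M_{cb}A(\Gamma\times\Gamma)$, then $\Gamma$ is virtually abelian.*

*Proof.* Let $C$ be the cb-multiplier norm of $1_\nabla$. Suppose that $[\Gamma:H]=\infty$, and choose $g_1,\dots,g_n$ as in Lemma 4. Define elements of $\Gamma\times\Gamma$ by
$$s_\epsilon=(a(\epsilon),a(\bar\epsilon)),\qquad t_\delta=(a(\bar\delta),a(\delta)).$$
Then $s_\epsilon t_\delta^{-1}\in\nabla$ if and only if $a(\epsilon)a(\bar\delta)^{-1}a(\bar\epsilon)a(\delta)^{-1}=e$. This is equivalent to $P(\epsilon,\delta)=Q(\epsilon,\delta)$. Hence
$$K(\epsilon,\delta):=1_\nabla(s_\epsilon t_\delta^{-1})=1_{S_n}(\epsilon+\delta).$$

By (F3), the $2^n\times2^n$ matrix $K$ factors as a product of two operators whose Hilbert–Schmidt norms have product at most $2^nC$. So the trace norm of $K$ is at most $2^nC$.

On the other hand, $K$ is real symmetric and acts by convolution with $1_{S_n}$ on $(\mathbb Z/2)^n$. The nonzero elements of $S_n$ form a basis of $(\mathbb Z/2)^n$. Therefore the eigenvalues of $K$ are the numbers $1+r_1+\dots+r_n$, one for each $(r_i)\in\{\pm1\}^n$.

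Let $X$ be a sum of $n+1$ independent uniform signs. Then $\mathbb EX^2=n+1$ and $\mathbb EX^4\le3(n+1)^2$. By symmetry and Hölder's inequality,
$$C\ge\mathbb E|1+r_1+\dots+r_n|=\mathbb E|X|\ge\frac{(\mathbb EX^2)^{3/2}}{(\mathbb EX^4)^{1/2}}\ge\sqrt{\frac{n+1}3}.$$
This fails for large $n$. Hence $[\Gamma:H]<\infty$.

In a finitely generated subgroup of $H$, the centre is the intersection of the centralizers of the generators, so it has finite index. Thus $H$ is amenable as a discrete group, and so is $\Gamma\times\Gamma$. By (F3), $1_\nabla\in B(\Gamma\times\Gamma)$. Now (3) and (4) show that $\Gamma$ is virtually abelian. ∎

## 5. The structure of virtually abelian groups

In Sections 5 and 6, $G$ is virtually abelian. Let $Z$ be the centre of $H$, and put
$$F=[H,H],\qquad k=[G:H],\qquad l=[H:Z].$$
In this section, representations and operator algebras are those of the underlying discrete groups.

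**Lemma 6.**

*(a) $H$ and $Z$ are open normal subgroups of finite index in $G$, and $F$ is a finite normal subgroup.*

*(b) Irreducible representations of $H$ have degree at most $l$. Every $\rho\in\hat F$ occurs in one of them, and all those in which $\rho$ occurs have the same degree $j_\rho$.*

*Proof.* (a) Let $N$ be an abelian subgroup of finite index. Passing to its closure, we may assume that $N$ is closed, and hence open. Clearly $N\subset H$, so $H$ is open and of finite index.

Let $h_1,\dots,h_m$ represent the cosets of $N$ in $H$. The subgroup $N\cap\bigcap_iC_G(h_i)$ is closed, has finite index, and lies in $Z$. So $Z$ is open and of finite index. By Schur's theorem, a group whose centre has finite index has finite commutator subgroup, so $F$ is finite. Both $Z$ and $F$ are characteristic in $H$, hence normal in $G$.

(b) In an irreducible representation $Z$ acts by scalars, so the degree is at most $l$. Irreducible representations separate the elements of $\mathbb CH$. So one of them is nonzero on the minimal central projection $E_\rho\in\mathbb CF$ belonging to $\rho$, which means that it contains $\rho$.

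Suppose that irreducible representations $\sigma$ and $\sigma'$ both contain $\rho$. Then $\operatorname{Hom}_F(\sigma,\sigma')\ne0$. The group $H$ acts on this finite-dimensional space by $T\mapsto\sigma'(h)T\sigma(h)^{-1}$. The action factors through the abelian group $H/F$, so it has a common eigenvector. Thus $\sigma'\cong\omega\otimes\sigma$ for a one-dimensional representation $\omega$, and the degrees agree. ∎

Put $E_j=\sum_{\rho:\,j_\rho=j}E_\rho\in\mathbb CF$. These are orthogonal projections with sum $1$. They are central in $\mathbb C\Gamma$, because conjugation by an element of $G$ permutes the $\rho$ with $j_\rho=j$. For an irreducible representation $\sigma$ of $H$,
$$\sigma(E_j)=I\ \text{ if }d_\sigma=j,\qquad\sigma(E_j)=0\ \text{ otherwise}.\tag{7}$$
Since $\tau(E_\rho)=d_\rho^2/|F|$, we have
$$J_s(G)=\sum_j(kj)^s\,\tau(E_j).\tag{8}$$

**Lemma 7.** *The pairs $(E_j,kj)$ with $E_j\neq0$ form a matrix family in $VN(\Gamma)$. Hence $J_s(G)\le L_s(\Gamma)$.*

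*Proof.* We regard $VN(Z)\subset VN(H)\subset VN(\Gamma)$.

By (7), all irreducible representations of $E_jC^*(H)$ have dimension $j$. It follows that $E_jVN(H)$ is of type $\mathrm I_j$. Indeed, it satisfies the standard polynomial identity of degree $2j$, so it is a sum of algebras of types $\mathrm I_d$ with $d\le j$. A nonzero summand with $d<j$ would give a unital $d$-dimensional representation of $E_jC^*(H)$, which is impossible. Choose $j\times j$ matrix units $m_{ab}\in VN(H)$ with $\sum_am_{aa}=E_j$.

The finite group $G/H$ acts on the abelian algebra $VN(Z)$ by the trace-preserving automorphisms $\alpha_g=\operatorname{Ad}\lambda(g)$.

*Claim.* If $g\notin H$ and $r\in VN(Z)$ is a nonzero projection, then there is a nonzero projection $r'\le r$ in $VN(Z)$ with $r'\alpha_g(r')=0$.

Suppose that some projection $r_1\le r$ in $VN(Z)$ is not fixed by $\alpha_g$. Then $r'=r_1(1-\alpha_g(r_1))$ works. It is nonzero because $r_1$ and $\alpha_g(r_1)$ are distinct and have equal trace.

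Otherwise $\alpha_g$ fixes $rVN(Z)$ pointwise. Then $\lambda(s)r=r$ for every $s$ in the set $\{gzg^{-1}z^{-1}:z\in Z\}$. This set is infinite, because $g^{-1}$ has infinitely many conjugates and $Z$ has finite index. So $r\delta_e\in\ell^2(\Gamma)$ is fixed by infinitely many left translations, and must be zero. Hence $r=0$, a contradiction. This proves the claim.

Let $t_1,\dots,t_k$ represent $G/H$. By Zorn's lemma, choose a projection $q\in VN(Z)$ that is maximal subject to $q\alpha_g(q)=0$ for all $g\notin H$. The projection $r=1-\sum_i\alpha_{t_i}(q)$ is invariant. If it were nonzero, then $k-1$ applications of the claim would give a nonzero $r'\le r$ with $r'\alpha_g(r')=0$ for all $g\notin H$. Then $q+r'$ would contradict maximality. Thus $\sum_i\alpha_{t_i}(q)=1$.

The projection $q$ commutes with $VN(H)$, and $q\lambda(g)q=0$ for $g\notin H$. Consequently the elements
$$\lambda(t_i)\,q\,m_{ab}\,\lambda(t_{i'})^*\qquad(1\le i,i'\le k,\ \ 1\le a,b\le j)$$
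form a system of $kj\times kj$ matrix units. The diagonal ones have sum $\sum_i\alpha_{t_i}(q)E_j=E_j$. The last assertion follows from (8). ∎

## 6. Optimal approximate diagonals

Let $\mathcal T=A(G)\hat\otimes A(G)$. The subgroup $Z$ is open and of finite index, so $A(G)$ is a finite direct sum of translates of $A(Z)\cong L^1(\hat Z)$. Also
$$A(Z)\hat\otimes A(Z)\cong L^1(\hat Z\times\hat Z)\cong A(Z\times Z).$$
Hence, up to an equivalent norm, $\mathcal T$ is a finite direct sum of translates of $A(Z\times Z)$, one on each coset of $Z\times Z$. We call these summands *blocks*. In particular, elements of $\mathcal T$ are determined by their values on $G\times G$.

For $v\in\mathcal T$, let $\|v\|_{(p)}$ be the norm of its image in $A_p(G)\hat\otimes A_p(G)$. By (F2), $\|v\|_{(p)}\le\|v\|_{(2)}=\|v\|_{\mathcal T}$.

**Lemma 8.** *Let $\pi$ be a continuous unitary representation of $G$ of finite degree $n$, and put $K_\pi(x,y)=\operatorname{tr}\pi(x^{-1}y)$. Suppose that $p=2$ or that $\pi$ is monomial. Then*
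$$\|K_\pi v\|_{(p)}\le n^{1+\theta}\|v\|_{(p)}\qquad(v\in\mathcal T).$$

*Proof.* In a suitable orthonormal basis $(\mathbf e_a)$, the matrices $\pi(x)$ and their transposes are isometries of both $\ell^p_n$ and $\ell_n^{p'}$. For $1\le a\le n$ and $\epsilon\in\{\pm1\}^n$, put $c_{a,\epsilon}(x)=(\pi(x)\epsilon)_a$.

Given $\xi\in L^p(G)$ and $\eta\in L^{p'}(G)$, define
$$\xi_i(t)=\xi(t)\,(\pi(t^{-1})\epsilon)_i,\qquad\eta_i(t)=\eta(t)\,(\pi(t)^{\mathsf T}\mathbf e_a)_i.$$
Then $c_{a,\epsilon}\cdot[\xi,\eta]=\sum_i[\xi_i,\eta_i]$. By Hölder's inequality,
$$\sum_i\|\xi_i\|_p\|\eta_i\|_{p'}\le\Big(\sum_i\|\xi_i\|_p^p\Big)^{1/p}\Big(\sum_i\|\eta_i\|_{p'}^{p'}\Big)^{1/p'}=n^{1/p}\|\xi\|_p\|\eta\|_{p'}.$$
So $c_{a,\epsilon}$ multiplies $A_p(G)$ with norm at most $n^{1/p}$. The same holds for its complex conjugate.

Averaging over uniform signs $\epsilon$ gives
$$K_\pi(x,y)=\sum_{a,b}\overline{\pi_{ab}(x)}\,\pi_{ab}(y)=\sum_{a=1}^n\mathbb E_\epsilon\,\overline{c_{a,\epsilon}(x)}\,c_{a,\epsilon}(y).$$
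This yields the bound $n\cdot n^{2/p}=n^{1+\theta}$. ∎

**Proposition 9.** *We have $\mathrm{AM}(A_p(G))\le J_1(G)$. If every irreducible representation of $H$ is monomial, then $\mathrm{AM}(A_p(G))\le J_\theta(G)$.*

*Proof.* *Step 1: kernels attached to characters of $Z$.* For a continuous character $\chi\in\hat Z$, put
$$\Sigma_\chi=\operatorname{Ind}_Z^H\chi,\qquad\pi_\chi=\operatorname{Ind}_H^G\Sigma_\chi,\qquad\kappa_\chi=\frac1{kl}K_{\pi_\chi}.$$
These representations are continuous, since $Z$ is open. Extend $\chi$ by zero outside $Z$. The formula for induced characters gives
$$\frac1l\operatorname{tr}\Sigma_\chi(h)=\chi(h)\quad(h\in H),\qquad\kappa_\chi(x,y)=\frac1k\sum_{i=1}^k\chi(t_i^{-1}x^{-1}y\,t_i).\tag{9}$$

Decompose $\Sigma_\chi=\bigoplus\sigma$ into irreducibles, listed with multiplicity. Then $\pi_\chi=\bigoplus\operatorname{Ind}_H^G\sigma$. The summand $\operatorname{Ind}_H^G\sigma$ has degree $kd_\sigma$, and it is monomial if $\sigma$ is.

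Call $p$ *admissible* if $p=2$ or if the monomial hypothesis holds. For admissible $p$ and $v\in\mathcal T$, Lemma 8 and (7) give
$$\|\kappa_\chi v\|_{(p)}\le\frac1{kl}\sum_\sigma(kd_\sigma)^{1+\theta}\,\|v\|_{(p)}=\sum_j(kj)^\theta\,\frac{\operatorname{tr}\Sigma_\chi(E_j)}l\,\|v\|_{(p)}.\tag{10}$$

For fixed $v\in\mathcal T$, the map $\chi\mapsto\kappa_\chi v\in\mathcal T$ is bounded and continuous. To see this, use (9). The kernel $\kappa_\chi$ vanishes on the off-diagonal cosets of $Z\times Z$. On each diagonal block it acts as an average of $k$ characters of $Z\times Z$ that depend continuously on $\chi$. Multiplication by a character is a translation in $L^1(\hat Z\times\hat Z)$, and translation is strongly continuous.

*Step 2: concentrating near the diagonal.* Let $U\subset Z$ be a neighbourhood of $e$ with $U\cap F=\{e\}$. Choose a continuous positive definite function $\phi_U$ on $Z$ that is supported in $U$, satisfies $\phi_U(e)=1$, and is invariant under conjugation by $G$. This is possible because $G$ acts on $Z$ through the finite group $G/H$. Extend $\phi_U$ by zero to $G$, and put
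$$\Phi_U(x,y)=\phi_U(x^{-1}y).$$

By Bochner's theorem, $\phi_U=\int_{\hat Z}\chi\,d\mu_U(\chi)$ for a Radon probability measure $\mu_U$. By (9) and the invariance of $\phi_U$,
$$\Phi_Uv=\int_{\hat Z}\kappa_\chi v\,d\mu_U(\chi)\qquad(v\in\mathcal T),$$
where the right side is a Bochner integral in $\mathcal T$. The first identity in (9) and the condition $U\cap F=\{e\}$ give
$$\int_{\hat Z}\frac{\operatorname{tr}\Sigma_\chi(E_j)}l\,d\mu_U(\chi)=\sum_{x\in F}E_j(x)\phi_U(x)=E_j(e)=\tau(E_j).$$
Integrating (10) and using (8), we obtain for admissible $p$
$$\|\Phi_Uv\|_{(p)}\le J_\theta(G)\,\|v\|_{(p)}.\tag{11}$$
In particular, taking $p=2$, each $\Phi_U$ multiplies $\mathcal T$ with norm at most $J_1(G)$.

*Step 3: the approximate diagonal.* Suppose that $v\in\mathcal T$ vanishes on the diagonal of $G\times G$. Then $v$ is a limit of elements $v_0$ whose supports are compact and disjoint from the diagonal. On the diagonal blocks this is (F6), applied to the diagonal subgroup of $Z\times Z$. On the other blocks it is the density of compactly supported elements.

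For each such $v_0$ we have $\Phi_Uv_0=0$ once $U$ is small. The multipliers $\Phi_U$ are uniformly bounded, so
$$\|\Phi_Uv\|_{\mathcal T}\to0\quad\text{as $U$ shrinks to }\{e\}.\tag{12}$$

Let $(b_\gamma)$ be an approximate identity for $A(G)$ bounded by $1$, and put
$$w_{\gamma,U}=\Phi_U\cdot(b_\gamma\otimes b_\gamma).$$
Then $\|w_{\gamma,U}\|_{\mathcal T}\le J_1(G)$ and $\Delta(w_{\gamma,U})=b_\gamma^2$. For $a\in A(G)$,
$$a\cdot w_{\gamma,U}-w_{\gamma,U}\cdot a=\Phi_U\cdot(ab_\gamma\otimes b_\gamma-b_\gamma\otimes b_\gamma a).$$
For fixed $\gamma$, this tends to $0$ as $U$ shrinks, by (12).

Given a finite subset of $A(G)$ and a tolerance, choose first $\gamma$ and then $U$. This produces an approximate diagonal for $A(G)$ bounded by $J_1(G)$.

By (F2), its image is an approximate diagonal for $A_p(G)$ with the same bound. Under the monomial hypothesis, (11) improves that bound to $J_\theta(G)$. ∎

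## 7. Proofs of the theorems, and consequences

**Proof of Theorem A.** The implication 1⇒2 is Proposition 9, and 2⇒3 is trivial. The implication 3⇒1 follows from Proposition 3 and equation (3).

A virtually abelian group is amenable, so for such a group $A_{cb}(G)=A(G)$ isometrically, by (F3). With Proposition 9 this gives 1⇒4. Finally, 4⇒5 is (2), and 5⇒1 is Proposition 5. ∎

**Proof of Theorem B.** If $G$ is not virtually abelian, then all the quantities are infinite, by Theorem A together with (3) and (4).

Let $G$ be virtually abelian. Lemma 7, (4), (1) and Proposition 9 give
$$J_1(G)\le L_1(\Gamma)\le\mathrm{AD}(G)\le\mathrm{AM}(A(G))\le J_1(G).$$
Also $A_{cb}(G)=A(G)$ isometrically. The assertions about $A_p(G)$ follow from Lemma 7 and Propositions 3 and 9. ∎

**Corollary 10.** *The constant $\mathrm{AM}(A(G))$ depends only on the abstract group underlying $G$, and it is rational when finite. Moreover,*
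$$\mathrm{AM}(A(G_1\times G_2))=\mathrm{AM}(A(G_1))\,\mathrm{AM}(A(G_2)),$$
*and $\mathrm{AM}(A(G))=3/2$ if and only if the centre of $G$ has index $4$.*

*Proof.* The first sentence is clear from the formula for $J_1$. The other two statements are known for $\mathrm{AD}$ [Ch, Proposition 2.9 and Theorem 1.7], so they follow from Theorem B. ∎

This answers the question on products in [CG]. It also answers [Ch, Question 6.2], which [CG] settled for discrete groups.

**Corollary 11.** *Let $1<p<\infty$ and $\theta=2/\max(p,p')$. If $G$ is not abelian, then*
$$\mathrm{AM}(A_p(G))\ge\frac{1+2^\theta}{2}.$$
*Equality holds for the dihedral group of order $8$.*

*Proof.* We may assume that $G$ is virtually abelian. If $k\ge2$, then $J_\theta(G)\ge2^\theta$.

If $k=1$, then $|F|\ge2$. One-dimensional representations are trivial on $F$, so $j_\rho\ge2$ for every nontrivial $\rho$. Hence
$$J_\theta(G)\ge\frac1{|F|}+\Big(1-\frac1{|F|}\Big)2^\theta\ge\frac{1+2^\theta}2.$$
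The dihedral group of order $8$ is nilpotent, with $k=1$, $|F|=2$ and $j_\rho=1,2$. So Theorem B gives equality for it. ∎

**Corollary 12.** *$M_{cb}A(G)$ is amenable if and only if $G$ has a compact abelian subgroup of finite index.*

*Proof.* Either condition makes $G$ virtually abelian. For the first condition this follows from (2) and Proposition 5. Then $M_{cb}A(G)=B(G)$ by (F3). By [FR1, Corollary 2.4], $B(G)$ is amenable exactly when $G$ has a compact abelian subgroup of finite index. ∎

Two related questions are not settled here. One is the exact value of $\mathrm{AM}(A_p(G))$ for $p\ne2$ without the monomial hypothesis. The other is the analogue of Theorem A for the closure of $A(G)$ in the ordinary multiplier norm.
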